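# The parametric isoperimetric conjectures of Guth and Liokumovich

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every continuous family of integral cycles in Euclidean space has a continuous family of fillings satisfying the isoperimetric inequality. The constant is arbitrarily close to Almgren's optimal one, whatever the number of parameters. For finite coefficient groups, we show that the homological Plateau problem can be solved continuously in $p$ parameters, up to a factor $1+\varepsilon$ and an additive error of order $p^{(n-k-1)/n}$. These results prove two conjectures of Guth and Liokumovich in every dimension and codimension. We also disprove their third, "optimistic", isoperimetric conjecture.

## 1. Introduction

Let $X$ be a compact polyhedron of dimension at most $p$, where $p\ge1$. Let $F(x)$, $x\in X$, be a family of $k$-cycles, continuous in the flat norm. Can one choose fillings $H(x)$ that depend continuously on $x$ and have controlled mass $\mathbf M$? Direct interpolation over the skeleta of $X$ loses a constant factor in each dimension. Guth and Liokumovich [GL] made three conjectures.

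**(I)** [GL, Conjecture 1.4]. For integral cycles in $\mathbb R^n$, one can achieve $\mathbf M(H)\le c(n)\mathbf M(F)^{(k+1)/k}$, with a constant independent of $p$.

**(II)** [GL, Conjecture 1.3]. For contractible, sufficiently localized families of relative mod 2 cycles in a domain $\Omega\subset\mathbb R^n$, one can achieve
$$\mathbf M(H)\le c(\Omega)\left(p^{\frac{n-k-1}{n}}+\mathbf M(F)\,p^{-\frac1n}\right).\tag{1}$$

**(III)** [GL, Optimistic Conjecture 1.2]. For contractible families of relative mod 2 cycles in $[0,1]^n$, one can achieve $\mathbf M(H)\le c(n)\max\{1,\mathbf M(F)^{\frac{n-k-1}{n-k}}\}$.

### Previous results

For a single cycle, Almgren [A2] proved the isoperimetric inequality with the optimal constant
$$\gamma_k=\frac1{(k+1)\sigma_k^{1/k}},\qquad \sigma_k=\mathcal H^k(S^k).$$
All three conjectures are immediate when $k=n-1$. Concerning (I), Guth and Liokumovich note that even a constant subexponential in $p$ would be of interest. They also ask whether $c(n)$ can be replaced by $c(k)$.

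Conjecture (II) was proved in [GL] for $k=0$, $n=2$. Staffa proved it for $k=0$ and all $n$ [St1], and proved a parametric coarea inequality for 1-cycles [St2]. On this basis [GL] credits him with the case $k=1$.

These inequalities were proposed as a route to the Weyl law for the volume spectrum in higher codimension, extending [LMN]. Wu [Wu] has recently proved that law by a different gluing argument. To my knowledge, (I) was open in codimension at least two, and (II) was open for $2\le k\le n-2$.

### New results

Throughout, $G$ is a normed abelian group with $|g|\ge1$ for $g\neq0$, such as $\mathbb Z$ or $\mathbb Z_2$. The members of a family are supported in a common compact set. *Continuous* refers to the flat norm, and *$\mathbf M$-continuous* to the stronger mass norm. A family of cycles is *contractible* if it is homotopic to the zero family.

**Theorem A.** Let $1\le k<n$ and $\varepsilon>0$. For every continuous family $F$ of finite-mass $k$-cycles in $\mathbb R^n$ with coefficients in $G$, there is an $\mathbf M$-continuous family $H$ such that, for all $x\in X$,
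$$\partial H(x)=F(x),\qquad \mathbf M(H(x))\le(1+\varepsilon)\,\gamma_k\,\mathbf M(F(x))^{\frac{k+1}k}.$$

This proves (I), with a constant independent of both $p$ and $n$. Round spheres show that $\gamma_k$ cannot be lowered.

Let $\operatorname{Fill}_K(Z)$ denote the infimum of the masses of chains in $K$ with boundary $Z$.

**Theorem B.** Let $G$ be finite, $0\le k<n$ and $\varepsilon>0$. Let $K\subset\mathbb R^N$ be a compact Lipschitz neighborhood retract that can be covered by $C_Ks^{-n}$ balls of radius $s$ for every $s\le1$. Every contractible continuous family $F$ of $k$-cycles in $K$ has an $\mathbf M$-continuous family $H$ of fillings in $K$ with
$$\mathbf M(H(x))\le(1+\varepsilon)\operatorname{Fill}_K(F(x))+C(K,G,\varepsilon)\,p^{\frac{n-k-1}n}.$$

**Corollary C.** Conjecture (II) holds for all $0\le k<n$, without any localization hypothesis. It also holds for every finite $G$, and on compact Riemannian manifolds with or without boundary.

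**Proposition D.** If $1\le k\le n-2$, then (III) is false, and the exponent of $p$ in Theorem B is optimal.

### Method and credits

Our argument has features in common with the scheme by which Canevari, Le, Oliver-Bonafoux and Orlandi [CLOO] obtain the homological Plateau problem as the $\Gamma$-limit of Sobolev energies. They work with chains over a normed group whose nonzero elements have norm bounded below. They choose a grid by averaging, so that its skeleton contributes only a small error. They move inside a cobordism class by inserting dipoles, that is, by adding boundaries.

We work with families of chains over such groups. An averaged grid splits the difference between a filling and an almost minimizing filling into many small dipoles. We insert them one at a time, on regions of $X$ whose boundaries are in general position. At most $2p$ insertions are then incomplete at any parameter, however many have been made. For Theorem A, the insertions are paths along which the mass stays below its initial value, and the lower bound on the group norm supplies a density bound.

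Counting exceptional pieces by the dimension of $X$ appears in Guth's bend-and-cancel construction [Gu] and in Wu's iteration [Wu]. Section 5 adapts the pull-tight and combinatorial arguments of Almgren and Pitts [Pi]. Lemma 5 uses Michael's selection method [Mi]. Proposition 4 is an interpolation result that needs no hypothesis excluding concentration of mass. Zhou [Zh] removed that hypothesis in codimension one.

## 2. Standard facts

Let $\mathsf C_j(K)$ be the group of flat $j$-chains supported in $K$, with flat norm $\mathcal F$. Let $\mathsf Z_j(K)$ be the subgroup of cycles and $\mathsf M_j(K)$ the subgroup of finite-mass chains. The first two are complete for $\mathcal F$, and the third is complete for $\mathbf M$.

We use restriction, slicing, Lipschitz push-forward and the homotopy formula [Fl, W1]. The mass measure $\|S\|(U)$ of an open set $U$ is lower semicontinuous in $S$. For a Lipschitz homotopy $h$, the map $(t,S)\mapsto h_{t\#}S$ is continuous. We also use the following.

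**(R) Rectifiability** [W2]. Finite-mass chains are rectifiable. Thus $\|S\|=\theta\,\mathcal H^j\llcorner E$, with $E$ rectifiable and $\theta\ge1$. The associated varifold $|S|$ depends continuously on $S$ in the mass norm.

**(D) Deformation** [Fl, W1]. If $\mathbf M(T)+\mathbf M(\partial T)<\infty$ and $h>0$, then $T=P+R+\partial W$. Here $P$ is a cellular chain of a cubical grid of side $h$, and $\mathbf M(R)\le Ch\,\mathbf M(\partial T)$. All three chains lie within distance $Ch$ of $\operatorname{spt}T$.

**(S) Small cycles.** In a compact Lipschitz neighborhood retract $K$, every chain $T$ can be written as $A+\partial B$, with $A,B$ in $K$ and $\mathbf M(A)+\mathbf M(B)\le C\mathcal F(T)$. If $K$ is convex, any $C>1$ works. If $T$ is a cycle of sufficiently small flat norm, one can take $A=0$, after increasing $C$. These are standard consequences of slicing, deformation and retraction; see [A1, §1] and [CLOO, §1.4].

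## 3. Families that are continuous in mass

In this section $K$ is compact and convex, $j\ge1$, and $X$ may be any open subset of a compact polyhedron of dimension at most $p$. A *tolerance* is a positive continuous function on $X$.

Let $D_t$, $0\le t\le1$, be push-forward by the dilation of ratio $t$ about a fixed point of $K$. It increases neither $\mathbf M$ nor $\mathcal F$, and $D_0=0$ in positive dimensions.

**Lemma 1.** Let $Y$ be a compact metric space and $S:Y\to\mathsf M_j(K)$ be $\mathbf M$-continuous. Let $h_t:K\to K$ be a Lipschitz homotopy through $\lambda$-Lipschitz maps, and let $\eta>0$. There is an $\mathbf M$-continuous homotopy $\Gamma$ from $h_{0\#}S$ to $h_{1\#}S$ with
$$\mathbf M(\Gamma(y,t))\le\lambda^j\mathbf M(S(y)),\qquad \mathcal F(\Gamma(y,t)-h_{t\#}S(y))\le\eta.$$

*Proof.* Put $\mu=\sum2^{-i}\|S(y_i)\|$, where $(y_i)$ is dense in $Y$. This measure has no atoms, and every $\|S(y)\|$ is absolutely continuous with respect to it. By Fubini's theorem for $\mu\times\mu$, almost every linear function $u$ has only $\mu$-null level sets. For such $u$, the map $(y,s)\mapsto S(y)\llcorner\{u<s\}$ is $\mathbf M$-continuous and has compact image.

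Subdivide $[0,1]$. On $[t_i,t_{i+1}]$ use
$$h_{t_{i+1}\#}(S(y)\llcorner\{u<s\})+h_{t_i\#}(S(y)\llcorner\{u\ge s\}),$$
with $s$ running across $u(K)$. The mass bound is immediate. The flat bound holds for a fine subdivision, by uniform continuity. ∎

**Lemma 2.** Let $H:X\to\mathsf C_j(K)$ be continuous and let $\eta$ be a tolerance. Then $H=A+\partial B$, where $A,B$ are $\mathbf M$-continuous families in $K$ and
$$\mathbf M(A)+\mathbf M(B)\le2(p+1)\mathcal F(H)+\eta .$$

*Proof.* Choose a locally finite partition of unity $(t_i)_{i\ge1}$, points $x_i$ and numbers $\eta_i>0$ with two properties. At most $p+1$ of the $t_i$ are nonzero at any point. Whenever $t_i(x)>0$, we have $\mathcal F(H(x)-H(x_i))\le\eta_i\le\eta(x)$.

Write $H(x_i)=A_i+\partial B_i$ with $\mathbf M(A_i)+\mathbf M(B_i)\le\mathcal F(H(x_i))+\eta_i$. Lemma 1 gives paths $A_i(t)$ and $B_i(t)$ within flat distance $\eta_i$ of $D_tA_i$ and $D_tB_i$. Set $s_i=t_1+\dots+t_i$, $s_0=0$, and
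$$A'=\sum_i\big(A_i(s_i)-A_i(s_{i-1})\big),\qquad B'=\sum_i\big(B_i(s_i)-B_i(s_{i-1})\big).$$
The terms with $t_i=0$ vanish. Since $H=\sum_i(D_{s_i}-D_{s_{i-1}})H$, we obtain
$$\mathbf M(A')+\mathbf M(B')\le2(p+1)(\mathcal F(H)+2\eta),\qquad \mathcal F(H-A'-\partial B')\le6(p+1)\eta.$$
Repeat on the successive remainders with tolerances $2^{-l}\eta$, and sum. The series converge locally uniformly in mass. This gives the statement with $C_p\eta$ in place of $\eta$, which suffices. ∎

**Lemma 3.** Let $\mathcal C\subset\mathsf M_j(K)$ be compact in the flat norm, and let $\varepsilon>0$. There is $\delta>0$ with the following property. Suppose $Z\in\mathcal C$, $\Delta$ is a simplex, and $S:\partial\Delta\to\mathsf M_j(K)$ is $\mathbf M$-continuous with $\mathcal F(S-Z)\le\delta$. Then $S$ has an $\mathbf M$-continuous extension to $\Delta$ with
$$\mathcal F(S-Z)\le\varepsilon,\qquad \max_\Delta(1+\mathbf M(S))\le(1+\varepsilon)\max_{\partial\Delta}(1+\mathbf M(S)).$$

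*Proof.* By compactness it suffices to treat a single $Z$. Fix a small $\alpha>0$ and put $\lambda=1+3\alpha$.

By (R), there are finitely many disjoint compact sets $E_i$ whose union $E$ satisfies $\|Z\|(K\setminus E)<\alpha/4$, each lying in an $\alpha$-Lipschitz graph over a $j$-plane. Let $r_i$ be the vertical projection onto that graph. It is $(1+\alpha)$-Lipschitz, and $|r_i(z)-z|\le2\operatorname{dist}(z,E_i)$.

Take a logarithmic cutoff $\psi:[0,\infty)\to[0,1]$ with very small support, such that $|s\psi'(s)|\le\alpha$ and $\psi=1$ on some interval $[0,a]$. Near $E_i$ put
$$f(z)=z+\psi(\operatorname{dist}(z,E_i))\,(r_i(z)-z),$$
and put $f(z)=z$ elsewhere. Compose with the nearest-point projection to $K$. The resulting map $f:K\to K$ is $\lambda$-Lipschitz and sends $\{\operatorname{dist}(\cdot,E)\le a\}$ into an $\mathcal H^{j+1}$-null set. If the support of $\psi$ is small enough, then $h_t=(1-t)\operatorname{id}+tf$ satisfies $\mathcal F(h_{t\#}Z-Z)\le\alpha$ for all $t$.

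We claim that, for small $\delta$, every $S\in\mathsf M_j(K)$ with $\mathcal F(S-Z)\le\delta$ satisfies
$$\mathbf M(f_\#(S-Z))\le\lambda^j\big(\mathbf M(S)-\mathbf M(Z)+\alpha\big).\tag{2}$$
Write $S-Z=A+\partial B$ with $\mathbf M(A)+\mathbf M(B)\le2\delta$. By slicing, there is a set $U=\{\operatorname{dist}(\cdot,E)<t\}$, with $a/2<t<a$, such that
$$\mathbf M\big((S-Z)\llcorner U-\partial(B\llcorner U)\big)\le2\delta+4\delta/a\le\alpha/4.$$
By (R), $f_\#(B\llcorner U)=0$. Lower semicontinuity on $\{\operatorname{dist}(\cdot,E)<a/2\}$ gives $\|S\|(U)\ge\mathbf M(Z)-\alpha/2$ for small $\delta$. Therefore
$$\|S-Z\|(K\setminus U)\le\mathbf M(S)-\mathbf M(Z)+3\alpha/4,$$
and (2) follows.

Now use Lemma 1 to deform the given family $S$ to $f_\#S=f_\#Z+f_\#(S-Z)$. Use it again, with dilations, to contract the second summand. By (2), the mass never exceeds $\lambda^j(\mathbf M(S)+\alpha)$. The flat distance to $Z$ can be kept below $\lambda^{j+1}\delta+2\alpha$. The homotopy ends at the constant $f_\#Z$, so it defines the required extension when $\alpha$ and $\delta$ are small. ∎

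**Proposition 4.** Let $H:X\to\mathsf M_j(K)$ be continuous in the flat norm, and let $\eta$ be a tolerance. There is an $\mathbf M$-continuous family $B$ in $K$ such that $H+\partial B$ is $\mathbf M$-continuous and
$$\mathbf M(B)\le\eta,\qquad \mathbf M(H+\partial B)\le(1+\eta)\mathbf M(H)+\eta.$$

*Proof.* Let $\rho:X\to[0,\infty)$ be continuous and proper, and put $X_i=\{\rho\le i+2\}$. Choose positive numbers
$$\delta_0(i)\le\dots\le\delta_p(i)\le\min_{X_i}\eta,$$
nonincreasing in $i$, so that Lemma 3 holds for $\mathcal C=H(X_i)$, $\varepsilon=\delta_l(i)$ and $\delta=3\delta_{l-1}(i)$.

Each $x$ has a neighborhood $O_x$ such that:

- $\rho$ varies by less than 1 on $O_x$;
- $H(O_x)$ has flat diameter at most $\delta_0(\lfloor\rho(x)\rfloor+1)$;
- $\mathbf M(H(x))<\mathbf M(H(y))+\eta(y)$ for $y\in O_x$, by lower semicontinuity.

Triangulate $X$ so that the closed star of each vertex $v$ lies in some $O_{x_v}$. Put $S(v)=H(x_v)$ and $i(\Delta)=\lfloor\min_\Delta\rho\rfloor$, so that $\Delta\subset X_{i(\Delta)}$.

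We extend $S$ over the skeleta, keeping $\mathcal F(S-H)\le2\delta_l(i(\Delta))$ on each $l$-simplex $\Delta$. On $\partial\Delta$, the family lies within $3\delta_{l-1}(i(\Delta))$ of any fixed value of $H$ on $\Delta$. Thus Lemma 3 gives the next extension.

The result is $\mathbf M$-continuous and satisfies
$$\mathcal F(S-H)\le2\eta,\qquad 1+\mathbf M(S)\le(1+\eta)^p(1+\mathbf M(H)+\eta).$$
By Lemma 2, $S-H=A+\partial B$ with $\mathbf M(A)+\mathbf M(B)\le C_p\eta$. Then $H+\partial B=S-A$ is $\mathbf M$-continuous. Starting with a smaller tolerance gives the stated bounds. ∎

## 4. The Plateau problem in families

In this section $X$ is compact, and $K,G,F$ are as in Theorem B.

### 4.1. An initial filling

**Lemma 5.** There is an $\mathbf M$-continuous family $H_0$ in $K$ with $\partial H_0=F$.

*Proof.* Call a complete normed abelian group *flexible* if, for each $m\ge0$, every continuous map $f$ from $S^m$ with sufficiently small supremum norm extends to the ball with norm at most $C_m\|f\|_\infty$.

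Let $q:\Gamma\to\Gamma'$ be a Lipschitz homomorphism of complete normed abelian groups. Assume that every sufficiently small $y$ has a preimage of norm at most $C|y|$, and that $\Gamma$ and $\ker q$ are flexible. We claim that every sufficiently small continuous map $f$ from a compact polyhedron of dimension at most $m$ to $\Gamma'$ has a continuous lift of norm at most $C_m\|f\|_\infty$. It then follows that $\Gamma'$ is flexible.

The claim is clear for $m=0$. For the inductive step, triangulate so that $f$ oscillates by at most $\eta\ll\|f\|_\infty$ on simplices. We build a map $a$ over the skeleta with
$$\|a\|_\infty\le C\|f\|_\infty,\qquad \|qa-f\|_\infty\le C\eta.$$
Start by lifting the vertex values. Suppose $a$ is defined on $\partial\Delta$, and let $v$ be a vertex of $\Delta$. By induction on $m$, the map $qa-f(v)$ on $\partial\Delta$ has a lift $e$ of norm at most $C\eta$. Then $a-a(v)-e$ takes values in $\ker q$. Extend it in $\ker q$, and extend $e$ in $\Gamma$. This extends $a$.

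For small $\eta$ we get $\|qa-f\|_\infty\le\|f\|_\infty/2$. Iterating on the remainder and summing proves the claim.

To prove the lemma, we may replace $K$ by a polyhedral neighborhood and retract at the end. For $j\ge1$, dilation shows that $\mathsf C_j$ of a convex polytope is flexible. Apply the claim and (S) to the sum map
$$\mathsf C_j(K_1)\times\mathsf C_j(K_2)\to\mathsf C_j(K_1\cup K_2),$$
whose kernel is $\mathsf C_j(K_1\cap K_2)$. Induction on the number of convex pieces shows that $\mathsf C_j(K)$ is flexible. It also shows that every small family is a sum of continuous families supported in the convex pieces.

Next apply the claim and (S) to $\partial:\mathsf C_{j+1}(K)\to\mathsf Z_j(K)$, whose kernel is $\mathsf Z_{j+1}(K)$. Downward induction on $j$ shows that the cycle groups are flexible, and that small families of cycles have small continuous fillings.

A contractible family is a finite sum of arbitrarily small families. Hence $F=\sum\partial H_i$, where each $H_i$ is continuous and supported in a convex piece. Write $H_i=A_i+\partial B_i$ by Lemma 2, and take $H_0=\sum A_i$. ∎

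### 4.2. Splitting a cycle into dipoles

Put
$$j=k+1,\qquad b=p^{-j/n},\qquad \Pi=pb=p^{(n-j)/n}\ge1.$$
A *dipole of size $\beta$* is a $j$-cycle $Z$ together with an $\mathbf M$-continuous path $Z(t)$ of cycles in $K$, such that $Z(0)=0$, $Z(1)=Z$ and $\mathbf M(Z(t))\le\beta$. Dipoles can be added, and their sizes add.

**Lemma 6.** There is $C_0=C_0(K,G)$ such that the following holds with $\beta=C_0b$. For every $\varepsilon>0$ and every finite-mass $j$-cycle $Z$ in $K$, there are disjoint Borel sets $E_1,\dots,E_I$ and dipoles $Z_1,\dots,Z_I$ of size $\beta$ with
$$\|Z\|\Big(K\setminus\bigcup E_i\Big)+\sum_i\mathbf M(Z_i-Z\llcorner E_i)\le\varepsilon\mathbf M(Z)+C_\varepsilon\Pi.\tag{3}$$
The constant $C_\varepsilon$ is independent of $p$ and $Z$. The number $I$ is bounded in terms of $K,G,\varepsilon,p$ and an upper bound for $\mathbf M(Z)$.

*Proof.* Let $\mu=\|Z\|$. We choose a small $\alpha$ depending on $\varepsilon$, and then a small $\sigma$ depending on $\alpha$. Put $s_0=\sigma p^{-1/n}$.

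*The grid.* Consider the half-open dyadic cubes of sides $2^{-l}s_0$, $l\ge0$, translated by a vector $a\in[0,s_0)^N$. Select the maximal cubes $Q$ that meet $K$ and satisfy $\mu(3Q)\le b$. Since $\mu$ has no atoms, they form a finite disjoint cover of $K$. Write $s_Q$ for their sides.

If $s_Q<s_0$, the parent $\hat Q$ has $\mu(3\hat Q)>b$. So there are at most $6^N\mathbf M(Z)/b$ selected cubes of each side less than $s_0$. There are at most $Cs_0^{-n}$ of side $s_0$. Summing a geometric series gives
$$\sum_Qs_Q^j\le C\sigma^j\mathbf M(Z)+C\sigma^{j-n}\Pi.\tag{4}$$

Fix $y\in K$. As $a$ varies, the side of the selected cube containing $y$ takes at most three values. Indeed, suppose cubes $Q,Q'$ containing $y$ were selected for two translations, with $s_{Q'}\ge8s_Q$. Then $3\hat Q\subset3Q'$, contradicting $\mu(3\hat Q)>b\ge\mu(3Q')$.

For each fixed side $s$, the proportion of translations for which $y$ lies within $\alpha s$ of a grid hyperplane is at most $2N\alpha$. By averaging, we can therefore fix $a$ so that
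$$\sum_Q\mu\{y\in Q:\operatorname{dist}(y,\partial Q)\le\alpha s_Q\}\le6N\alpha\,\mathbf M(Z).\tag{5}$$

*Closing the pieces.* By slicing, choose $E_Q=\{y\in Q:\operatorname{dist}(y,\partial Q)>t_Q\}$, with $0<t_Q<\alpha s_Q$, such that
$$\mathbf M(\partial(Z\llcorner E_Q))\le\frac{\mu(Q)}{\alpha s_Q}.$$
Apply (D) to $Z\llcorner E_Q$ with $h=\alpha^2s_Q$. The cellular part has at most $C_\alpha$ cells, and its coefficients are bounded because $G$ is finite. We obtain a cycle $Y_Q=\partial W_Q$, lying in a ball of radius $Cs_Q$ about $Q$, with
$$\mathbf M(Y_Q-Z\llcorner E_Q)\le C\alpha\,\mu(Q)+C_\alpha s_Q^j.\tag{6}$$
Choose $\sigma$ so that $C_\alpha\sigma^j\le\alpha$ and these balls lie in the domain of a fixed Lipschitz retraction $\pi$ onto $K$.

*The paths.* In the ball containing $Y_Q$, approximate $D_tY_Q$ by a path $\Gamma(t)$ using Lemma 1. By Lemma 2, $\Gamma(t)-D_tY_Q=A(t)+\partial B(t)$, with $\mathbf M(A)$ as small as we wish. Then
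$$Z_Q(t)=\pi_\#\big(\Gamma(t)-A(t)+A(0)\big)$$
is an $\mathbf M$-continuous path of cycles starting at 0. Its endpoint $Z_Q$ satisfies (6), up to a constant factor. It is a dipole of size $C(\mu(Q)+C_\alpha s_Q^j)\le C_0b$.

For small $\alpha$, (4), (5) and (6) give (3). The sizes sum to at most $C\mathbf M(Z)+C_\varepsilon\Pi$. Whenever two dipoles have size at most $\beta/2$, add them and unite their sets. This preserves (3). It ends with all but at most one size exceeding $\beta/2$, which bounds $I$. ∎

The next lemma finds a single dipole that improves many chains at once.

**Lemma 7.** For $0<\varepsilon<1/4$ there is $C'_\varepsilon$, independent of $p$, with the following property. For every $L$ there is $g>0$ such that, whenever $S\in\mathsf M_j(K)$ and a Borel set $\Sigma$ satisfy
$$\frac{\operatorname{Fill}_K(\partial S)+C'_\varepsilon\Pi}{1-2\varepsilon}\le\mathbf M(S)\le L,\qquad \mathcal H^j(\Sigma)\le2p\beta,$$
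there is a dipole $Z'$ of size $\beta$ with
$$\mathbf M(S'+Z')\le\mathbf M(S')-g$$
for every $S'\in\mathsf M_j(K)$ that agrees with $S$ outside $\Sigma$.

*Proof.* Choose $S^*$ with $\partial S^*=\partial S$ and $\mathbf M(S^*)\le\min\{\mathbf M(S),\operatorname{Fill}_K(\partial S)+1\}$. Apply Lemma 6 to $Z=S^*-S$. For every admissible $S'$, we have $\mathbf M(S'+Z_i)-\mathbf M(S')\le e_i$, where
$$e_i=\mathbf M(Z_i-Z\llcorner E_i)+(\|S^*\|-\|S\|)(E_i\setminus\Sigma)+\|Z\|(E_i\cap\Sigma).$$
Since $G$ is finite, $\|Z\|(\Sigma)\le C\Pi$. Using (3) and $\mathbf M(Z)\le2\mathbf M(S)$, we get
$$\sum e_i\le\mathbf M(S^*)-(1-2\varepsilon)\mathbf M(S)+C_\varepsilon\Pi+2\|Z\|(\Sigma).$$
This is at most $-1$ if $C'_\varepsilon$ is large. Hence some $e_i\le-1/I$, and $I$ is bounded independently of $S$ and $\Sigma$. ∎

### 4.3. Proof of Theorem B

Let $X\subset\mathbb R^d$, and take $H_0$ from Lemma 5. The function
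$$\ell(x)=\frac{\operatorname{Fill}_K(F(x))+C'_\varepsilon\Pi}{1-2\varepsilon}$$
is continuous, because $\operatorname{Fill}_K(F(x))$ and $\operatorname{Fill}_K(F(y))$ differ by at most $\mathbf M(H_0(x)-H_0(y))$. Fix $L$ greater than $\max\ell$ and $\max\mathbf M(H_0)$, and take $g$ from Lemma 7.

We construct finite closed covers $\mathcal P_1,\mathcal P_2,\dots$ of $X$, with a dipole $Z_P$ of size $\beta$ assigned to each member $P$. A *branch* at $x$ after $r$ rounds is a chain
$$H_0(x)+Z_{P_1}+\dots+Z_{P_r},\qquad x\in P_l\in\mathcal P_l .$$
Let $m_l(x)$ count the members of $\mathcal P_l$ that contain $x$. We maintain two conditions:

**(a)** $\sum_{l\le r}(m_l(x)-1)\le p$ for every $x$.

**(b)** Every branch at $x$ has mass less than $\max\{\ell(x),L-rg\}$.

Both hold for $r=0$. Suppose they hold after $r$ rounds.

*Local improvement.* Fix $x$. By (a), the rounds with $m_l(x)\ge2$ contribute at most $2p$ members containing $x$ in total. By (R), each of their dipoles is carried by a set of $\mathcal H^j$-measure at most $\beta$. So all branches at $x$ agree outside a set $\Sigma$ with $\mathcal H^j(\Sigma)\le2p\beta$.

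If every branch has mass less than $\ell(x)$, put $Z_x=0$. Otherwise Lemma 7 gives a dipole $Z_x$ that lowers the mass of every branch by at least $g$.

In both cases, adding $Z_x$ gives (b) for $r+1$ at $x$. It does so throughout a neighborhood $O_x$. Indeed, $H_0$ is $\mathbf M$-continuous, $\ell$ is continuous, and points near $x$ lie in no additional members of the closed covers.

*General position.* Cover $X$ by finitely many open coordinate boxes $R_i$ with $\overline R_i\cap X\subset O_{x_i}$. Enlarge them slightly so that the face hyperplanes from all rounds are distinct, and any $m$ of them meet $X$ in dimension at most $p-m$.

This can be arranged one face at a time. The intersections already formed are finite unions of convex polytopes. All but finitely many translates of a hyperplane miss a given polytope or meet it in lower dimension. In particular, at most $p$ of the hyperplanes pass through any point of $X$.

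Let $\mathcal P_{r+1}$ consist of the sets
$$P_i=(X\cap\overline R_i)\setminus\bigcup_{i'<i}R_{i'},\qquad\text{with } Z_{P_i}=Z_{x_i}.$$
A point lying in $m$ of these sets lies on the boundaries of at least $m-1$ boxes. Thus (a) holds, and the induction is complete.

Stop when $L-rg<0$. Every branch at $x$ now has mass less than $\ell(x)$.

*Interpolation.* Each $y\in X$ has a neighborhood $N_y$ that meets only those members of the covers that contain $y$, and on which $\mathbf M(H_0-H_0(y))\le1$. Choose $\delta>0$ so that every $\delta$-ball in $X$ lies in some $N_y$. For each round, take a partition of unity $(\varphi_P)$ subordinate to the open $\delta$-neighborhoods of its members. Define
$$H(x)=H_0(x)+\sum_{l=1}^r\sum_{P\in\mathcal P_l}Z_P(\varphi_P(x)).$$
This family is $\mathbf M$-continuous, and $\partial H=F$.

Given $x$, choose $y$ so that the $\delta$-ball about $x$ lies in $N_y$. Every $P$ with $\varphi_P(x)>0$ contains $y$. A round with $m_l(y)=1$ therefore contributes to $H(x)$ exactly the dipole that it contributes to every branch at $y$. The other rounds number at most $p$ and involve at most $2p$ dipoles.

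So $H(x)$ differs from a branch at $y$ by mass at most $1+3p\beta$. Hence
$$\mathbf M(H(x))\le\ell(y)+1+3p\beta\le\ell(x)+3+3C_0\Pi.$$
Renaming $\varepsilon$ proves the theorem. ∎

### 4.4. Proof of Corollary C

Suppose a finite-mass $k$-cycle $Z$ bounds a finite-mass chain $T$ in $K$. Apply (D) to $T$, with $h\le h_0(K)$. The cellular part has at most $Ch^{-n}$ cells, and $\pi_\#(P+R)$ fills $Z$. Hence
$$\operatorname{Fill}_K(Z)\le C\big(h\,\mathbf M(Z)+h^{k+1-n}\big).\tag{7}$$
With $h=h_0p^{-1/n}$, Theorem B gives (1) for absolute cycles in $K$.

Now let $\Omega\subset\mathbb R^N$ be a compact $n$-manifold with nonempty boundary, possibly with corners. Put
$$\iota_\pm(z)=(z,\pm\operatorname{dist}(z,\partial\Omega)).$$
The double $K=\iota_+\Omega\cup\iota_-\Omega$ is locally bi-Lipschitz to an $n$-dimensional polyhedron. It therefore satisfies the hypotheses of Theorem B; see [A1, §1] for the retraction.

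If $F$ is a contractible family of relative cycles, then $\tilde F=\iota_{+\#}F-\iota_{-\#}F$ is a well-defined contractible family of absolute cycles. Its mass is at most $C\mathbf M(F)$. Fill it by an $\mathbf M$-continuous family satisfying (1). Restrict the fillings to $\{z_{N+1}>0\}$ and project to $\Omega$. The resulting flat chains $H$ are $\mathbf M$-continuous and satisfy (1), and $\partial H-F$ is supported in $\partial\Omega$. ∎

## 5. The sharp inequality

In this section $G$ need not be finite, and cycles have dimension $k\ge1$ and finite mass. Write $\omega_k$ for the volume of the unit $k$-ball.

### 5.1. Descents

Fix $\Lambda>0$. For a $k$-varifold $V$ and a compactly supported $C^1$ vector field $\xi$, put
$$J_V(\xi)=\delta V(\xi)+\Lambda\int|\xi|\,d\|V\|,$$
where $\delta V$ is the first variation. The functional $J_V$ is convex and positively homogeneous. Call $V$ *$\Lambda$-stationary in $U$* if $J_V(\xi)\ge0$ for all $\xi$ supported in $U$. This means that $\|\delta V\|\le\Lambda\|V\|$ there. We use two classical results.

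**Monotonicity** [All, 5.1]. For such $V$, the quantity $e^{\Lambda r}r^{-k}\|V\|(B(z,r))$ is nondecreasing while $B(z,r)\subset U$. Consequently $\|V\|$ has no atoms in $U$, and its density exists and is upper semicontinuous. The property "density at least 1 on the support" passes to limits of $\Lambda$-stationary varifolds.

**Almgren's inequality** [A2]. If $V\neq0$ is compactly supported, is $\Lambda$-stationary in $\mathbb R^n$, and has density at least 1 on its support, then
$$\|V\|(\mathbb R^n)\ge\mathcal H^k(\operatorname{spt}\|V\|)\ge\sigma_k(k/\Lambda)^k.\tag{8}$$
For this formulation, see [W3, 2.8] and [Sa, Theorem 1.5].

For a cycle $S$, let $T_\xi$ be the push-forward of $[0,1]\times S$ under $(t,z)\mapsto z+t\xi(z)$. Then $S+\partial T_\xi=(\operatorname{id}+\xi)_\#S$. For $\|\xi\|_{C^1}\le1/2$, expansion of the Jacobians gives
$$\mathbf M(S+\partial T_\xi)+\Lambda\mathbf M(T_\xi)\le\mathbf M(S)+J_{|S|}(\xi)+C\|\xi\|_{C^1}^2\|S\|(\operatorname{spt}\xi),\tag{9}$$
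where $C=C(n,\Lambda)$.

A *descent* of $S$ in a bounded open set $U$ is a continuous path $T_t$, $0\le t\le1$, of chains supported in $\overline U$, with $T_0=0$ and
$$\mathbf M(S+\partial T_t)+\Lambda\mathbf M(T_t)\le\mathbf M(S)\quad\text{for all }t.$$
Its *gain* is $\mathbf M(S)-\mathbf M(S+\partial T_1)$. Initial segments and concatenations of descents are descents.

Every $S$ has a descent in $U$ whose endpoint $S^*$ admits no descent in $U$ of positive gain. To see this, successively choose descents whose gains $g_i$ are at least half the supremum of the available gains. The $g_i$ are summable, and $\Lambda\mathbf M(T_t)\le2g_i$ along the $i$-th descent. So the concatenation converges in mass, and it is a descent by lower semicontinuity. A further descent of gain $g>0$ would force $g_i\ge g/2$ for all $i$.

By (9), $|S^*|$ is $\Lambda$-stationary in $U$. By (R) and upper semicontinuity, its density is at least 1 on its support in $U$.

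**Lemma 8.** Let $0<2s<r$, $\Lambda s<k$, $m>0$ and $a<e^{-\Lambda r}\omega_k(r-2s)^k$. There is $c>0$ such that every cycle $S$ with
$$\|S\|(B(y,s))\ge m,\qquad \|S\|(\overline B(y,r))\le a$$
has a descent in $B(y,r)$ of gain at least $c$.

*Proof.* Take $y=0$ and write $B_t=B(0,t)$. Suppose there are such cycles $S_i$ whose supremal gains tend to zero. Construct $S_i^*$ as above in the annulus $U=B_r\setminus\overline B_s$. The cycle is unchanged outside $\overline U$, and its mass has not increased. So $S_i^*$ satisfies the same two bounds.

A subsequence of $|S_i^*|$ converges in $B_r$ to a varifold $V$ with $\|V\|(\overline B_s)\ge m$ and $\|V\|(B_r)\le a$. Its density is at least 1 on its support in $U$. It is $\Lambda$-stationary in all of $B_r$: otherwise (9) would give descents of $S_i^*$, and hence of $S_i$, with gains bounded away from zero.

Suppose the support of $V$ misses $B_{2s}\setminus\overline B_s$. Take $\xi$ supported in $B_{2s}$ and equal to $-z$ near $\overline B_s$. Then $J_V(\xi)\le(\Lambda s-k)\|V\|(\overline B_s)<0$, which is impossible.

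So the support contains a point $z\in B_{2s}\setminus\overline B_s$. Monotonicity gives
$$a\ge\|V\|(B(z,r-2s))\ge e^{-\Lambda r}\omega_k(r-2s)^k,$$
a contradiction. ∎

### 5.2. Lowering the maximal mass

Let $F$ be as in Theorem A, supported in a closed ball $K$, and let $X\subset\mathbb R^d$. We work over the open set $X_+=\{F\ne0\}$. A function *vanishes at infinity* if it tends to zero outside compact subsets of $X_+$. All tolerances are now taken to be at most $\mathcal F(F)$, so they are bounded and vanish at infinity.

Fix $\gamma>\gamma_k$, and put $q=(k+1)/k$ and $\Psi(t)=\gamma t^q$. Let $\mathcal S$ be the class of continuous families of cycles in $K$ over $X_+$ whose mass is bounded and vanishes at infinity.

We say that $S\in\mathcal S$ *reduces to $S'$ with error $\eta$* if $S'=S+\partial T$ for a continuous family $T$ in $K$ with
$$\mathbf M(T)+\Psi(\mathbf M(S'))\le\Psi(\mathbf M(S))+\eta.\tag{10}$$
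Then $S'\in\mathcal S$. Reductions can be composed, and their errors add.

**Proposition 9.** For every $L>0$ there is $g>0$ with the following property. Every $S\in\mathcal S$ with $\mathbf M(S)\le L+g$ reduces, with any prescribed tolerance as error, to a family with mass at most $L-g$.

*Proof.* Since $\gamma>\gamma_k$, we can choose $\Lambda$ with
$$1/\Psi'(L)<\Lambda<k(\sigma_k/L)^{1/k}.$$
Then choose $0<\kappa<L/2$ such that
$$L+\kappa<\sigma_k(k/\Lambda)^k,\qquad \Lambda\Psi'(L-2\kappa)\ge1.\tag{11}$$
Put $\nu=3^d$.

*Step 1: a finite cover.* Let $\mathcal V$ be the compact set of $k$-varifolds supported in $K$ with mass in $[L-\kappa,L+\kappa]$. Neighborhoods are taken among the varifolds supported in the closed 1-neighborhood of $K$. We claim that each $V\in\mathcal V$ has an open neighborhood $\mathcal U$ of one of two types, for some $c>0$.

**(i)** There is $\xi$ with $\|\xi\|_{C^1}\le1$ and $J_W(\xi)\le-c$ for all $W\in\mathcal U$.

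**(ii)** There are $\nu$ balls $B_i$ whose closed concentric triples are disjoint. Every cycle $S$ with $|S|\in\mathcal U$ satisfies $\|S\|(\overline B_i)\le\kappa/(3\nu)$ and has a descent of gain at least $c$ in $B_i$, for each $i$.

If $V$ is not $\Lambda$-stationary, we have type (i). Otherwise, (8) and (11) give a point of its support with density less than 1. The density is upper semicontinuous and the support has no isolated points, so there are infinitely many such points. Choose $\nu$ of them, $y_1,\dots,y_\nu$. For small $r$,
$$\|V\|(\overline B(y_i,r))<e^{-\Lambda r}\omega_kr^k<\kappa/(3\nu).$$
For suitable $s,m,a$, the hypotheses of Lemma 8 hold strictly for $\|V\|$ at each $y_i$. They persist in a neighborhood of $V$, which is therefore of type (ii).

Choose a finite cover $(\mathcal U_a)$ of $\mathcal V$ by such sets, a common $c$, and a partition of unity $(\chi_a)$ on $\mathcal V$ with $\operatorname{spt}\chi_a\subset\mathcal U_a$. Fix a small $\tau\le1/2$, depending only on these data. In particular, require that
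$$(\operatorname{id}+\xi)_\#\operatorname{spt}\chi_a\subset\mathcal U_a\quad\text{whenever }\|\xi\|_{C^1}\le\tau.$$
Take $0<g<\min\{\kappa/4,c\tau/8\}$. By Proposition 4, we may assume that $S$ is $\mathbf M$-continuous with mass at most $L+2g$.

*Step 2: vector fields.* Let $\zeta:\mathbb R\to[0,1]$ be continuous, equal to 0 below $L-\kappa$ and to 1 above $L-\kappa/2$. Summing over the sets of type (i), put
$$w(x)=\zeta(\mathbf M(S(x)))\sum\chi_a(|S(x)|),\qquad \xi_x=\tau\,\zeta(\mathbf M(S(x)))\sum\chi_a(|S(x)|)\,\xi_a.$$
Let $\phi_x=\operatorname{id}+\xi_x$, $T_1(x)=T_{\xi_x}$ and $S_1(x)=\phi_{x\#}S(x)$. We have $\|\xi_x\|_{C^1}\le\tau w$ and, by convexity, $J_{|S(x)|}(\xi_x)\le-c\tau w$. For small $\tau$, we get from (9) and the area formula
$$\mathbf M(S_1)+\Lambda\mathbf M(T_1)\le\mathbf M(S)-c\tau w/2,\qquad \Lambda\mathbf M(T_1)\le\kappa/3.\tag{12}$$

The maps $\phi_x$ are diffeomorphisms, so $\mathbf M(S_1)$ is continuous. Thus $X_1=\{\mathbf M(S_1)\ge L-2g\}$ is compact. On $X_1$, (12) gives $\zeta(\mathbf M(S))=1$ and $w<1$. So for $x\in X_1$ there is a set $\mathcal U_a$ of type (ii) with $\chi_a(|S(x)|)>0$, and then $|S_1(x)|\in\mathcal U_a$.

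*Step 3: disjoint descents.* Take a fine cubical grid in $\mathbb R^d$. For each cube $Q$ meeting $X_1$, choose $v_Q\in Q\cap X_1$. Step 2 gives $Q$ a list of $\nu$ balls in which $S_1(v_Q)$ has descents of gain at least $c$.

We can assign one ball to each cube so that adjacent cubes receive balls with disjoint closures. Repeatedly take a smallest ball remaining on the lists of the unassigned cubes, and assign it to its cube. From the lists of the adjacent unassigned cubes, delete the balls whose closures meet its closure. The assigned ball lies in the triple of each deleted ball, so each list loses at most one ball. A cube has at most $\nu-1$ neighbors, so no list becomes empty.

Let $T^Q_t$ be a descent of gain at least $c$ in the ball $B_Q$ assigned to $Q$. It satisfies
$$\Lambda\mathbf M(T^Q_t)\le\|S_1(v_Q)\|(\overline B_Q)\le\kappa/(3\nu).$$
Take continuous functions $\theta_Q:\mathbb R^d\to[0,1]$, equal to 1 on $Q$ and supported in $\frac32Q$. Define the continuous family
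$$T_2(x)=\sum_Q(\phi_x\circ\phi_{v_Q}^{-1})_\#\,T^Q_{\theta_Q(x)}.$$

Let the mesh of the grid tend to zero. Uniformly for $\theta_Q(x)>0$, the map $\psi=\phi_x\circ\phi_{v_Q}^{-1}$ tends to the identity in $C^1$, and
$$\mathbf M\big(S_1(x)-\psi_\#S_1(v_Q)\big)=\mathbf M\big(\phi_{x\#}(S(x)-S(v_Q))\big)\to0 .$$
At each $x$, at most $\nu$ summands are nonzero, and they come from mutually adjacent cubes. All the balls belong to a fixed finite collection. So for a fine grid these summands have disjoint supports, and their effects on the mass add.

Put $S'=S_1+\partial T_2$. It follows that
$$\mathbf M(S')+\Lambda\mathbf M(T_2)\le\mathbf M(S_1)+o(1).\tag{13}$$
The error is uniform and vanishes outside a fixed compact neighborhood of $X_1$ in $X_+$. At each point of $X_1$ some descent is completed, so there $\mathbf M(S')\le L+2g-c+o(1)$. Outside $X_1$ we have $\mathbf M(S')\le L-2g+o(1)$. Hence $\mathbf M(S')\le L-g$ for a fine grid.

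*Step 4: the cost.* For a fine grid, $T=T_1+T_2$ satisfies $\Lambda\mathbf M(T)\le\kappa$, and it vanishes where $\mathbf M(S)<L-\kappa$. By (11) and the convexity of $\Psi$,
$$\mathbf M(T)+\Psi\big(\mathbf M(S)-\Lambda\mathbf M(T)\big)\le\Psi(\mathbf M(S)).$$
By (12) and (13), $\mathbf M(S')\le\mathbf M(S)-\Lambda\mathbf M(T)+o(1)$. A tolerance is bounded below on compact sets, so (10) follows.

Finally, push $T$ and $S'$ forward by the nearest-point projection to $K$. This fixes $S$ and increases no mass. ∎

### 5.3. Proof of Theorem A

*Filling a family in $\mathcal S$.* Given $S_0\in\mathcal S$, consider the numbers $L>0$ such that $S_0$ reduces, with every prescribed error, to a family of mass at most $L$. Their infimum is zero, since Proposition 9 rules out a positive infimum.

Given a tolerance $\eta$, we can therefore choose successive reductions $S_{l+1}=S_l+\partial T_l$ with errors $2^{-l-1}\eta$ and $\sup\mathbf M(S_l)\to0$. Summing (10) gives
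$$\sum_{l\ge m}\mathbf M(T_l)\le\Psi(\mathbf M(S_m))+2^{-m}\eta.$$
So $H'=-\sum T_l$ converges uniformly, is continuous, and satisfies
$$\partial H'=S_0,\qquad \mathbf M(H')\le\gamma\,\mathbf M(S_0)^q+\eta.\tag{14}$$

*Passing from $F$ to $\mathcal S$.* Fix a small $\alpha>0$, and take $\eta=\alpha\min\{1,\mathcal F(F),\mathcal F(F)^q\}$. Recall that $\mathcal F\le\mathbf M$. Proposition 4 gives an $\mathbf M$-continuous family $S=F+\partial B$ on $X_+$ with
$$\mathbf M(B)\le\eta,\qquad \mathbf M(S)\le(1+2\alpha)\mathbf M(F).$$

By Lemma 2, $S=A+\partial A'$, and $A$ is a cycle. Adding the cone over $A$ to $A'$ gives an $\mathbf M$-continuous family $R$ with $\partial R=S$ and
$$\mathbf M(R)\le e:=C(p,K)\,\mathcal F(F).$$
Choose a continuous $t:X_+\to[0,1]$ equal to 1 where $\alpha\mathbf M(S)^q\le e$, and to 0 where $\alpha\mathbf M(S)^q\ge2e$. Put $S_0=D_tS$. Then $\alpha\mathbf M(S_0)^q\le2e$, so $S_0\in\mathcal S$. Moreover,
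$$S-S_0=\partial(R-D_tR),\qquad \mathbf M(R-D_tR)\le2\min\{e,\alpha\mathbf M(S)^q\}.$$

With $H'$ from (14), the continuous family $H=H'+(R-D_tR)-B$ fills $F$ on $X_+$. Its mass vanishes at infinity, and
$$\mathbf M(H)\le\big((\gamma+2\alpha)(1+2\alpha)^q+2\alpha\big)\,\mathbf M(F)^q.$$

Apply Proposition 4 once more to make $H$ continuous in mass on $X_+$ without changing its boundary. Its mass still vanishes at infinity, so its extension by zero is $\mathbf M$-continuous on $X$. Taking $\gamma$ close to $\gamma_k$ and $\alpha$ small proves the theorem. ∎

## 6. Proof of Proposition D

Use mod 2 coefficients and put $I=[0,1]$. The space of relative cycles of codimension $m$ in $I^d$ is weakly equivalent to $K(\mathbb Z_2,m)$. A family is a *$P$-sweepout* if it detects the $P$-th cup power of the fundamental class.

By the theorem of Gromov and Guth [Gu, Theorem 1], every $P$-sweepout has supremal mass at least $C^{-1}P^{m/d}$, and some $P$-sweepout has mass at most $CP^{m/d}$. By passing to a skeleton, its parameter space can be taken of dimension $mP$.

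Put $m=n-k-1\ge1$. Let $z(y)$, $y\in Y$, be such a $P$-sweepout of $I^{n-1}$ by $k$-cycles. Define relative cycles in $I^n$ by
$$F(y,t)=z(y)\times\{t\},\qquad (y,t)\in Y\times I.$$
This family is contractible, by letting $t$ decrease to 0. Its mass is at most $CP^{m/(n-1)}$.

Let $H$ be any continuous family of relative fillings. Then
$$z(y)\times I+H(y,t)-H(y,0)-z(y)\times[0,t]$$
is a homotopy of relative cycles from $z\times I$ to $H(\cdot,1)-H(\cdot,0)$.

Taking the product with $I$ preserves the fundamental class, because it carries the sweepout by parallel planes to the sweepout by parallel planes. Thus $H(\cdot,1)-H(\cdot,0)$ is a $P$-sweepout of $I^n$, and
$$\sup\mathbf M(H)\ge C^{-1}P^{m/n}.$$

Conjecture (III) would give $\sup\mathbf M(H)\le CP^{m^2/((n-1)(m+1))}$. This exponent is smaller than $m/n$, because
$$(n-1)(m+1)-mn=k>0.$$
So (III) fails for large $P$.

Finally, double $F$ as in §4.4. Optimizing $h$ in (7) gives
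$$\operatorname{Fill}_K(\tilde F)\le C\big(1+\mathbf M(F)^{m/(m+1)}\big)=o(P^{m/n}).$$
The family has $p=mP+1$ parameters. Every $\mathbf M$-continuous filling of $\tilde F$ restricts to a relative filling of $F$, so its supremal mass is at least $C^{-1}p^{m/n}$. The exponent in Theorem B is therefore optimal. ∎
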